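\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\Alph{subsection}}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}
\newtheorem{theorem}{Theorem}[section]
\renewcommand{\thetheorem}{\arabic{section}.\arabic{theorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\im}{\operatorname{im}}

\title{Consistent interactions of massless fields of integer spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

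\begin{document}
\maketitle

\begin{abstract}
The Poincar\'e invariant interactions of massless gauge fields of integer spin
with positive kinetic terms in four dimensional flat spacetime are classified,
to all orders in the fields and with no bound on the number of derivatives.
Infinitely many spins are allowed, with finitely many fields of each.
Up to a local field redefinition and an electric-magnetic duality rotation of
neutral photons, every interaction is a sum of decoupled sectors.
One sector lives on the flat metric. It consists of Yang--Mills fields, scalars,
and neutral fields of spin $s\ge2$ that interact only through their linear curvatures.
Each of the other sectors is a generally covariant theory of a single metric,
Yang--Mills fields and scalars. The duality rotation cannot be omitted.
It follows that the zilch, chiral and higher stress-energy currents of free fields
are never sources of a gauge field, and that a cubic vertex which is consistent
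at the next order extends to all orders.
\end{abstract}

\section{Introduction}

Free massless fields in flat spacetime carry infinitely many local conserved currents.
In four dimensions, Anco and Pohjanpelto \cite{AP} found all of those that are built
from the field strength. Apart from linear currents, they are stress-energy, zilch
and chiral currents, labelled by Killing spinors. The same authors pointed out a use
for this list: the lowest order source in a nonlinear gauge field equation must be
a conserved current of the free fields.

The question behind this remark goes back to Fronsdal \cite{Fronsdal,FangFronsdal}.
Given a collection of free massless gauge fields, what are all the nonlinear theories
that reduce to it and keep its gauge invariance? For spins $1$ and $2$ the known
analyses lead to Yang--Mills theory and general relativity \cite{Wald,BBH},
and self-interacting gravitons cannot be coupled to each other by terms with at most
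two derivatives \cite{BDGH}. For arbitrary spins the cubic vertices have been listed
\cite{BBB,MMR,CJM}, and gauge invariant vertices with more legs have been related
to curvatures \cite{JT2,FKM}. Many obstructions are known for $s>2$
\cite{Weinberg,CM,AD,BBvD,Porrati,BBL}. The results closest to ours are the
four-particle and quartic consistency tests \cite{BC,MR,Taronna,RT,Serrani},
which rule out higher spin couplings that deform the gauge symmetry.
These works indicate what the answer should be. To our knowledge, however,
the action itself has not been determined to all orders for a general spectrum.

In this paper we solve the problem for integer spins in four dimensional flat spacetime.
We show that every interaction can be brought, by a local change of variables,
to an explicit normal form, and that every such normal form is consistent.
The list is the expected one, with one addition. A graviton may couple to a
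combination of the electric field of one photon and the magnetic field of another,
and then the sectors separate only after a duality rotation.

The proof has two main ingredients. A depth estimate from commutative algebra shows
that a local vertex is determined, up to field redefinitions, by its values on complex
plane waves. A local analysis at zero momentum shows that a cubic vertex can be written
with curvatures unless it couples a gauge field to a non-trivial conserved charge.
We also use several established ideas: the global symmetries induced by Killing tensors
\cite{BBvD,JT1}, Weinberg's soft limit \cite{Weinberg}, the non-additivity of higher powers
of momentum \cite{CM}, the algebra formed by several gravitons \cite{BDGH},
and duality rotations of Lagrangians \cite{GZ}.

In Sec.~\ref{results} we state the results and outline the method.
Gauge invariant vertices are classified in Sec.~\ref{vertices}, and the charges
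to which gauge fields can couple in Sec.~\ref{charges}.
The classification of interactions is completed in Sec.~\ref{allorders}.
Some remarks follow in Sec.~\ref{remarks}.

\section{Method and main results}
\label{results}

Let $\cF_s$ be the space of doubly trace-free symmetric tensors of rank $s$ on
Minkowski space, and $\cG_s$ the space of trace-free symmetric tensors of rank $s-1$,
with $\cG_0=0$. For each integer $s\ge0$ fix a finite dimensional Euclidean space $U_s$,
whose vectors label the species of spin $s$. The field $\phi$ takes values in
$\bigoplus_s\cF_s\otimes U_s$ and the gauge parameter $\xi$ in
$\bigoplus_s\cG_s\otimes U_s$. The free action and gauge transformations are
\begin{equation}
S_2=\tfrac12\int\langle\phi,E\phi\rangle\,d^4x,\qquad
(K\xi)_{a_1\cdots a_s}=\partial_{(a_1}\xi_{a_2\cdots a_s)},\qquad EK=0 .
\end{equation}
Here $E$ is the self-adjoint second order Fronsdal operator \cite{Fronsdal},
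with the sign that gives every field positive energy.
The \emph{curvatures} of a spin $s$ field are the gauge invariant spinor
\begin{equation}
\Psi_{A_1\cdots A_{2s}}=\partial_{(A_1}{}^{A_1'}\cdots\partial_{A_s}{}^{A_s'}
\phi_{A_{s+1}\cdots A_{2s})A_1'\cdots A_s'}
\end{equation}
and its primed counterpart $\bar\Psi$. On solutions these are the field strengths
of Ref.~\cite{AP}. The curvature of a scalar is the scalar itself.

An \emph{interaction} is a pair of real formal series
\begin{equation}
S=S_2+S_3+S_4+\cdots,\qquad
\delta_\xi\phi=K\xi+R_1(\xi,\phi)+R_2(\xi,\phi)+\cdots
\end{equation}
with $\delta_\xi S=0$. The term $S_N$ is the integral of an expression of degree $N$
in $\phi$ and its derivatives, and $R_j$ is a differential expression that is linear in $\xi$
and of degree $j$ in $\phi$. All terms have constant coefficients and are covariant
under the connected Lorentz group. Put $R_0=K$ and write $R\cdot S$ for the variation of
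$S$ along $R$. The part of degree $n$ of $\delta_\xi S=0$ is
\begin{equation}
R_0\cdot S_{n+1}+R_1\cdot S_n+\cdots+R_{n-1}\cdot S_2=0 .
\label{noether}
\end{equation}
Nothing is assumed about parity or about the gauge algebra.
Two interactions are \emph{equivalent} if their actions are related by an orthogonal
transformation of each $U_s$ and a redefinition $\phi\to\phi+O(\phi^2)$ given by a
real, local, covariant formal series.

Each $S_N$, each $R_j$, and each term of a redefinition may itself be a formal series
in the number of derivatives. Lorentz covariance bounds the spin of any one field in a
term by the spins of the others and the number of derivatives. Hence every identity below
is a finite sum once its external species and its number of derivatives are fixed,
and it is always to be read in this way.

\subsection{Classification results}

A \emph{standard theory} is built from the following data.
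\begin{enumerate}
\item[(1)] The fields are divided into sectors $\alpha=0,1,\dots,r$.
A sector $\alpha\ge1$ contains exactly one spin $2$ field $h_\alpha$ and no field of higher spin.
Its metric is $g_\alpha=\eta+\gamma_\alpha h_\alpha$, with a constant $\gamma_\alpha\ne0$.
Sector $0$ has the metric $g_0=\eta$ and contains all other fields of spin $s\ge2$.
\item[(2)] The spin $1$ fields of each sector form a connection for a compact Lie algebra,
possibly with abelian factors. This algebra acts orthogonally on the scalars of that sector
and trivially on all fields of spin $s\ge2$.
\item[(3)] Each sector has a Lorentz and gauge invariant formal series $W_\alpha$
with terms of degree at least three. Its arguments are the scalars, the Yang--Mills curvature,
the Weyl tensor of $g_\alpha$ (if $\alpha\ge1$) or the curvatures $\Psi,\bar\Psi$
of the fields of spin $s\ge2$ (if $\alpha=0$), and their covariant derivatives.
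\end{enumerate}
The action is a sum over sectors. Each sector contributes the Einstein--Hilbert action
of $g_\alpha$ (if $\alpha\ge1$) or the free action of its fields of spin $s\ge2$ (if $\alpha=0$),
the minimally coupled Yang--Mills and scalar kinetic terms, and $\int W_\alpha\,d\mathrm{vol}_{g_\alpha}$.
The kinetic terms are normalized so that the quadratic part is $S_2$.

A spin $1$ field is a \emph{neutral photon} if its generator is central and acts trivially
on the scalars. The neutral photons enter a standard action $S$ only through their
field strengths $F^I$. Let $\Lambda$ be a unitary matrix, indexed by these photons,
with $\operatorname{Im}\Lambda$ invertible. Put
$a=(\operatorname{Re}\Lambda)(\operatorname{Im}\Lambda)^{-1}$ and $b=(i-a)\Lambda$.
Then $a$ is real and symmetric, and $b$ is real and invertible.
Regard the $F^I$ as unconstrained two-forms, introduce new potentials $A^I$, and form
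\begin{equation}
S^\sharp=S+\int\big(\tfrac12a_{IJ}F^I\wedge F^J+b_{IJ}F^I\wedge dA^J\big).
\label{dual}
\end{equation}
The \emph{duality rotation} of $S$ by $\Lambda$ is the action obtained from
$S^\sharp$ by eliminating the $F^I$ through their own field equations.

\begin{proposition}\label{exist}
Standard theories and their duality rotations are interactions.
\end{proposition}

Our main result is the converse.

\begin{theorem}\label{main}
Every interaction is equivalent to a standard theory or to a duality rotation of one.
\end{theorem}

If there are finitely many fields and each $S_N$ and $R_j$ has finitely many derivatives,
then the proof gives a redefinition and series $W_\alpha$ with the same property.

Theorem~\ref{main} rests on a classification of the currents that can be sources.
A \emph{Killing tensor} will mean a parameter with $K\xi=0$. By \eqref{noether} with $n=2$,
the operator $R_1(\xi,\cdot)$ is then a symmetry of $S_2$. Its Noether current is the
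quadratic current to which the gauge field couples.

\begin{theorem}\label{sources}
In any interaction, the Killing tensors act as follows on free solutions modulo gauge.
For spin $1$ they act as a compact Lie algebra, trivially on all fields of spin $s\ge2$.
For spin $2$ they act on each sector as constant multiples of Lie derivatives.
For spin $s\ge3$ they act trivially.
\end{theorem}

In particular, no zilch or chiral current, and no stress-energy current of rank greater
than two, is the source of a gauge field. The proof of Theorem~\ref{main} also shows
that consistency one order further is the only obstruction.

\begin{corollary}\label{unobstructed}
Let $N\ge3$, and suppose that \eqref{noether} holds for all $n\le N$.
Then $S_2+\cdots+S_N$ is the truncation of an interaction.
\end{corollary}

\subsection{Preliminaries}

We work with complex momenta, and write $E(p)$, $K(p)$ for the symbols of $E$, $K$.
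The terms with given species and a given number of derivatives form a finite dimensional space.
So the objects constructed below can be made real, Lorentz covariant, and symmetric in
identical legs by averaging, and we do this without further comment.

We recall the plane wave solutions of one Fronsdal field \cite{Fronsdal}.
For $p\ne0$ the map $K(p)$ is injective, and $\ker E(p)=\im K(p)$ unless $p^2=0$.
For $p=\lambda\tl\ne0$ the quotient $\ker E(p)/\im K(p)$ has the basis
\begin{equation}
\varepsilon_{s}=\Big(\frac{\mu\tl}{\langle\mu\lambda\rangle}\Big)^{\otimes s},\qquad
\varepsilon_{-s}=\Big(\frac{\lambda\tilde\mu}{[\tl\tilde\mu]}\Big)^{\otimes s},
\label{pol}
\end{equation}
with a single vector $\varepsilon_0$ when $s=0$. These classes do not depend on the
reference spinors $\mu,\tilde\mu$. Under $(\lambda,\tl)\to(c\lambda,c^{-1}\tl)$,
$\varepsilon_h$ is multiplied by $c^{-2h}$. The only non-zero curvature of the plane wave
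$\varepsilon_{-s}e^{ip\cdot x}$ is $\Psi\propto\lambda^{\otimes2s}e^{ip\cdot x}$, and that of
$\varepsilon_se^{ip\cdot x}$ is $\bar\Psi\propto\tl^{\otimes2s}e^{ip\cdot x}$.

The space of \emph{states} is $\cH=\bigoplus_{h\in\mathbb Z}\cH^h$, where
$\cH^h=U_{|h|}\otimes\C$. A state $e\in\cH^h$ labels the plane wave
$\varepsilon_h\otimes e\;e^{ip\cdot x}$. The Euclidean structure gives a Hermitian product
on $\cH$, and a bilinear pairing $(\cdot,\cdot)$ between $\cH^{-h}$ and $\cH^h$.

Near a null momentum $k\ne0$ the polarizations extend off the light cone.
Choose a null vector $n$ with $n\cdot k\neq0$, and null vectors $m_\pm$
spanning a complement of $n$ in $n^\perp$. The tensors
\begin{equation}
\hat\varepsilon_{\pm s}(p)=\Big(m_\pm-\frac{m_\pm\cdot p}{n\cdot p}\,n\Big)^{\otimes s}
\label{offshell}
\end{equation}
are transverse and trace-free, and on the cone they are proportional to \eqref{pol}
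with $\mu\tilde\mu=n$. They are orthogonal to $\im K(p)$, and
$E(p)\hat\varepsilon=p^2\hat\varepsilon$ up to a constant factor that we suppress.
Since $E(p)$ is symmetric, in a holomorphic frame near $k$ we have
\begin{equation}
E(p)=p^2\,\mathbf 1\ \oplus\ (\text{invertible})\ \oplus\ 0 ,
\label{block}
\end{equation}
where the first block is spanned by \eqref{offshell} and the last is $\im K(p)$.
Near a non-null momentum only the last two blocks occur.
We draw two consequences.

First, the sequence of $\C[p]$-modules
\begin{equation}
0\to\C[p]\otimes\cG_s\xrightarrow{\,K\,}\C[p]\otimes\cF_s
\xrightarrow{\,E\,}\C[p]\otimes\cF_s\to M\to0
\label{resolution}
\end{equation}
is exact, where $M$ is defined as the cokernel. Indeed, a polynomial $v$ with $Ev=0$
equals $K\zeta$ for a unique $\zeta$ that is regular on $p\ne0$, and $\zeta$ is a polynomial
by Hartogs' theorem. So $M$ has projective dimension at most $2$.
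Away from $p=0$ it is locally the sum of a free module and copies of $\C[p]/(p^2)$.
Its fibre at $p$ is dual to $\ker E(p)$.

Second, call a polynomial in $x$ times $e^{ik\cdot x}$, $k\neq0$, a \emph{wave} of momentum $k$.
In momentum space this is a distribution supported at $k$. By \eqref{block}, a wave that
solves $E\phi=0$ is, modulo pure gauge waves, a unique sum of derivatives along the cone
of the plane waves $\hat\varepsilon(p)e^{ip\cdot x}$ at $p=k$.
Hence it is a plane wave modulo gauge if and only if each $(\partial_a-ik_a)\phi$ is pure gauge.

Theorem~\ref{main} is proved in four steps:
\begin{enumerate}
\item[(i)] show that a gauge invariant vertex is determined by its amplitude, and can be
written with curvatures when it has more than three legs;
\item[(ii)] show that a cubic vertex can be written with curvatures when all Killing tensors act trivially;
\item[(iii)] determine the action of the Killing tensors from \eqref{noether} with $n\le3$;
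\item[(iv)] compare the given interaction, order by order, with a model in which they act in the same way.
\end{enumerate}

\section{Classification of vertices}
\label{vertices}

Polarize a term of degree $N\ge3$ in the action, and fix its species and number of derivatives.
The result is a \emph{vertex}: a multilinear form $V(\phi_1,\dots,\phi_N)$
that depends polynomially on a point of $X_N=\{p_1+\dots+p_N=0\}$.
It is \emph{trivial} if it has the form $\sum_iV_i(\dots,E(p_i)\phi_i,\dots)$
with polynomial $V_i$. A trivial term in $S_N$ can be removed by a redefinition
$\phi\to\phi+O(\phi^{N-1})$. A vertex is \emph{gauge invariant} if it vanishes
whenever one $\phi_i$ lies in $\im K(p_i)$ and the others lie in $\ker E(p_j)$.
A \emph{curvature vertex} is one given by a polynomial in the curvatures and their derivatives.

Let $Z_N=\{\sum_i\lambda_i\tl_i=0\}\subset\C^{4N}$, and let $Z_N^\circ$ be the subset
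where all $\lambda_i$ and $\tl_i$ are non-zero. The \emph{amplitude} of a gauge invariant
vertex is its value on the polarizations \eqref{pol}. It is a regular function on $Z_N^\circ$,
because it does not depend on the reference spinors.

\begin{lemma}\label{kinematics}
(a) For $N\ge3$, any $l$ of the equations $p_i^2=0$ define a reduced local complete
intersection of codimension $l$ in the part of $X_N$ where all $p_i\ne0$.
(b) For $N\ge4$, $Z_N$ is irreducible and normal, and $Z_N\setminus Z_N^\circ$
has codimension two.
\end{lemma}

\begin{proof}
(a) A relation $\sum c_i\,d(p_i^2)=0$ on $X_N$ means that $c_ip_i$ is independent of $i$.
So the differentials are independent unless $l=N$ and all momenta are collinear.
That locus has dimension $N+1<3N-4$. The scheme therefore has the expected dimension and is
generically reduced. Being a local complete intersection, it is reduced.

(b) The map $\sum\lambda_i\tl_i$ is a submersion unless the $\lambda_i$ span at most a line
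and so do the $\tl_i$. Such points of $Z_N$ form a set of dimension at most $2N+1$.
So $Z_N$ is a complete intersection of dimension $4N-4$ for $N\ge3$.
For $N\ge4$ it is smooth in codimension one, hence normal, and a normal cone is irreducible.
The subset $\lambda_i=0$, or $\tl_i=0$, is $\C^2\times Z_{N-1}$, of dimension $4N-6$.
\end{proof}

\begin{proposition}\label{injective}
A gauge invariant vertex whose amplitudes vanish for all helicities is trivial.
\end{proposition}

\begin{proof}
Let $\mathbf M=M_1\otimes_\C\cdots\otimes_\C M_N$ be the product of the modules
\eqref{resolution} of the legs, a module over $\C[p_1,\dots,p_N]$. Put $q=\sum p_i$.
The vertices modulo trivial ones form the module $\mathbf M/q\mathbf M$.
The hypothesis says that $V$ vanishes in every fibre of this module at which all $p_i\ne0$.
Near such a point, by \eqref{block}, the module is a direct sum of structure sheaves of
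the reduced schemes in Lemma~\ref{kinematics}(a). So the class of $V$ is supported
on the locus where some $p_i=0$. It remains to show that no associated prime lies there.

Let $\fp\supset(q)$ be a prime ideal. Suppose that exactly $j$ momenta vanish identically on its
variety, and that exactly $l$ of the other $N-j$ are null there.
Tensoring local resolutions of the $M_i$ shows that $\mathbf M_\fp$ has projective dimension
at most $2j+l$. By the Auslander--Buchsbaum formula \cite{BH},
\[
\operatorname{depth}\mathbf M_\fp\ge\operatorname{ht}\fp-2j-l .
\]
If $N-j\ge3$, Lemma~\ref{kinematics}(a) gives $\operatorname{ht}\fp\ge4j+4+l$,
so the depth is at least $2j+4$. If $N-j=2$, then $j\ge1$ and the two remaining momenta are opposite.
Either $l=0$, or $l=2$ and $\operatorname{ht}\fp\ge4j+5$. In both cases the depth is at least $2j+3\ge5$.
The case $N-j=1$ cannot occur. If $j=N$, the depth is at least $2N\ge6$.

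Thus the depth is always at least $4$, and the four components of $q$ form a regular
sequence on $\mathbf M$. When $j\ge1$ the depth is at least $5$, so
$(\mathbf M/q\mathbf M)_\fp$ has positive depth and $\fp$ is not an associated prime.
\end{proof}

The set $Z_3^\circ$ has two components: $Z^+$, where the $\lambda_i$ are proportional,
and $Z^-$, where the $\tl_i$ are. The complex Lorentz group and the three rescalings
$(c_i\lambda_i,c_i^{-1}\tl_i)$ together have a dense orbit on each.
Hence a cubic amplitude with helicities $h_i$ has the familiar form \cite{BC}
\begin{equation}
A|_{Z^+}=g_+[23]^{a_1}[31]^{a_2}[12]^{a_3},\qquad
A|_{Z^-}=g_-\langle23\rangle^{-a_1}\langle31\rangle^{-a_2}\langle12\rangle^{-a_3},
\label{cubic}
\end{equation}
where $a_1=h_2+h_3-h_1$ and cyclically. For a vertex with $d$ derivatives,
$g_\pm=0$ unless $d=\pm(h_1+h_2+h_3)$.

\begin{theorem}\label{curvature}
A gauge invariant vertex is the sum of a curvature vertex and a trivial one in each of the
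following cases:
(a) $N\ge4$;
(b) $N=3$, all $a_i\ge0$ whenever $g_+\ne0$, and all $a_i\le0$ whenever $g_-\ne0$.
\end{theorem}

\begin{proof}
In both cases each amplitude is the restriction of a polynomial in the spinors.
In case (a) this follows from Lemma~\ref{kinematics}(b).
In case (b), suppose first that the helicities are not all zero. Then at most one of
$g_\pm$ is non-zero, and the corresponding monomial in \eqref{cubic} is a polynomial that
vanishes on the other component. If all helicities are zero the amplitude is constant,
since $Z^+$ and $Z^-$ intersect.

We may take the polynomial to have the same weight as the amplitude under each rescaling.
A monomial in one leg with the weight of helicity $-s$ has bidegree $(2s+j,j)$ in
$(\lambda,\tl)$, and it is the value of a $j$th derivative of $\Psi$ on that plane wave.
The same holds for helicity $s$ and $\bar\Psi$. So some curvature vertex has the given amplitudes,
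and Proposition~\ref{injective} applies to the difference.
\end{proof}

\section{Classification of conserved charges}
\label{charges}

Let $V$ be the trilinear form of $S_3$, let $A$ be its amplitude, and write
$R_\xi=R_1(\xi,\cdot)$. Up to a divergence, \eqref{noether} with $n=2$ reads
\begin{equation}
V(K\xi,\phi_2,\phi_3)+\langle R_\xi\phi_2,E\phi_3\rangle+\langle R_\xi\phi_3,E\phi_2\rangle=0 .
\label{first}
\end{equation}
It holds separately for the part $V^{(d)}$ of $V$ with $d$ derivatives and the part $R^{(d)}$ of $R$
with $d-1$ derivatives. The first two lemmas below use only \eqref{first}, so they also apply
to the difference of two interactions. We say that an operator \emph{acts trivially}
if it maps every plane wave solution to a pure gauge wave.

Fix a species $u\in U_s$ with $s\ge1$, and put $\ell=s-1$.
The Killing tensors of species $u$ are polynomials in $x$ of degree at most $\ell$.
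Those that are homogeneous of degree $t$ form the Lorentz representation with spinor valences
$(\ell-t,\ell+t)\oplus(\ell+t,\ell-t)$, taken only once if $t=0$ \cite{BB}.
For $t\geq1$ we identify the two parts of such a $\xi$ with polynomials $\xi'$ and $\xi''$
of these bidegrees in $(\lambda,\tl)$. They are complex conjugate when $\xi$ and $p$ are real.

\begin{lemma}\label{symbols}
Put $t=d-s$. Unless $0\le t\le\ell$, all Killing tensors of species $u$ act trivially
through $R^{(d)}$. If $0\le t\le\ell$, those of degree less than $t$ act trivially, and those
homogeneous of degree $t$ act on plane waves, modulo gauge, by matrices
\begin{equation}
\sigma_\xi=\xi(p,\dots,p)\,B_0\quad(t=0),\qquad
\sigma_\xi=\xi'\,B_t-\xi''\,B_t^\dagger\quad(t\ge1).
\label{sigma}
\end{equation}
Here $B_t=B_t(u)$ is a constant operator on $\cH$ that lowers helicity by $t$, and
$B_0^\dagger=-B_0$. If $B_t(u)=0$, then all Killing tensors of species $u$ act trivially
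through $R^{(d)}$.
\end{lemma}

\begin{proof}
We drop the superscript $(d)$. For a Killing tensor, \eqref{first} gives $ER_\xi+R_\xi^\dagger E=0$,
so $R_\xi$ maps solutions to solutions. Also $ER_\xi K=0$. By \eqref{resolution} and descending
induction on the degree in $x$, $R_\xi K=KL$ for some operator $L$.
So $R_\xi$ acts on solutions modulo gauge.

If all Killing tensors of species $u$ act trivially there is nothing to prove.
Otherwise let $t'$ be the least degree of one that does not.
Since $[\partial_a,R_\xi]=R_{\partial_a\xi}$, those homogeneous of degree $t'$ map plane waves
to plane waves modulo gauge. The entries of the resulting matrix $\sigma_\xi$ are holomorphic
for $\lambda,\tl\ne0$ and homogeneous of degree $d-1-t'$ in $p$. So they are polynomials
in $(\lambda,\tl)$. They depend linearly and covariantly on $\xi$, and the polynomials of each
bidegree form an irreducible representation. Hence each entry is a multiple of $\xi'$ or $\xi''$,
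or of $\xi(p,\dots,p)$ if $t'=0$. The bidegree fixes the change of helicity,
and comparing degrees gives $d-1-t'=\ell$, that is, $t'=t$.

It remains to check that $\sigma_\xi$ is anti-Hermitian for real $\xi$ and real future-pointing $p$.
The symplectic product of two wave packet solutions is $\int\langle\psi,E(\chi\psi')\rangle$,
where $\chi(x^0)$ is $0$ in the far past and $1$ in the far future.
Its variation under $R_\xi$ is $\int\langle\psi,E[\chi,R_\xi]\psi'\rangle$. This vanishes,
because $[\chi,R_\xi]$ has compact support in time and $E\psi=0$.
Since the kinetic terms are positive, the symplectic product induces the Hermitian product
of $\cH$ on positive frequency waves. The claim follows.
\end{proof}

The coefficients in \eqref{sigma} are constant Killing spinors.
When $B_t$ acts on a single field of spin $s'$, the case $t=0$ corresponds to the stress-energy
and zilch currents of Ref.~\cite{AP}, and the case $t=2s'$ to the chiral currents.
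The next lemma relates these charges to the amplitude.

\begin{lemma}\label{soft}
Fix $u\in U_s$ and states $e_2\in\cH^{h_2}$, $e_3\in\cH^{h_3}$.
Consider the amplitudes of $V^{(d)}$ whose first leg has species $u$ and helicity $h_1=\pm s$,
and whose other legs are $e_2,e_3$.
\begin{enumerate}
\item[(a)] If these amplitudes vanish, then $(e_3,\sigma_\xi e_2)=0$ for the matrices \eqref{sigma}.
\item[(b)] If $s=0$, or if all Killing tensors of species $u$ act trivially through $R^{(d)}$,
then $g_+\ne0$ implies $a_1\ge0$, and $g_-\ne0$ implies $a_1\le0$.
\item[(c)] If $h_1=s=d\geq1$ and $h_2+h_3=0$, then $g_+=c\,(e_3,B_0(u)e_2)$,
where $c\ne0$ depends only on $s$ and $h_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a null momentum $k=\lambda\tl\ne0$, and let $\hat e_2,\hat e_3$ be the two states with the
polarizations \eqref{offshell} near $k$ and $-k$. Give the first leg species $u$ and a momentum $p$
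near $0$. With exponentials removed, define holomorphic covectors on $\cF_s$ and $\cG_s$ by
\[
J(p)\phi=V^{(d)}\big(\phi,\hat e_2(k),\hat e_3(-k-p)\big),\qquad
C(p)\xi=-\big\langle R^{(d)}_\xi\hat e_2(k),\hat e_3(-k-p)\big\rangle .
\]
Then \eqref{first} becomes
\begin{equation}
J(p)K(p)=f(p)\,C(p),\qquad f=(k+p)^2=2k\cdot p+p^2 .
\label{JK}
\end{equation}
Pair $C$ with a polynomial parameter $\xi(x)$ by $C[\xi]=\xi(-i\partial_p)\cdot C(p)|_{p=0}$.
The cokernel of the transpose of $K(p)$ is supported at $p=0$, and under this pairing its dual is the space
of Killing tensors. So $C[\xi]=0$ for all Killing tensors if and only if $C=J'K$
for some holomorphic $J'$.

On the other hand, $-C[\xi]$ is obtained by testing the wave
$R^{(d)}_\xi(\hat e_2e^{ik\cdot x})$, as a distribution in momentum space, against $\hat e_3$.
Since $\hat e_3$ is orthogonal to $\im K$, the result vanishes if that wave is pure gauge.
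If $R^{(d)}_\xi$ acts by $\sigma_\xi$, it is a non-zero multiple of $(e_3,\sigma_\xi e_2)$.

(a) By hypothesis and \eqref{JK}, $J(p)$ vanishes on $\ker E(p)$ whenever $p\ne0$ and $f(p)=0$.
Away from the origin, $M/fM$ is locally a sum of structure sheaves of $\{f=0\}$ and
$\{f=p^2=0\}$. Both are reduced: the first is smooth, and the second is a complete intersection
that is transverse off the line through $k$. So the class of $J$ in $M/fM$ is supported at the origin.
There $M$ has depth at least $2$, by \eqref{resolution}, and $f$ is not a zero divisor on $M$.
Hence $M/fM$ has positive depth, and the class is zero.
Thus $J=J_0E+fJ'$ with holomorphic $J_0,J'$, and \eqref{JK} gives $C=J'K$.

(b) Now $C=J'K$, so $J''=J-fJ'$ satisfies $J''K=0$ identically.
The function $J''(\lambda_1\tl_1)\varepsilon_{h_1}(\lambda_1,\tl_1)$ is therefore independent of the reference
spinors. It is holomorphic near the origin away from $\lambda_1=0$ and $\tl_1=0$,
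and hence across these sets of codimension two. Consider the curve in $Z^+$ given by
\begin{equation}
\lambda_1=z\lambda,\quad \lambda_2=\lambda_3=\lambda,\quad \tl_2=\tl,\quad \tl_3=-\tl-z\tl_1,
\label{curve}
\end{equation}
with $\tl_1$ small, fixed and independent of $\tl$. On it $f=0$, so the amplitude stays bounded as $z\to0$.
Here $[23]$ is proportional to $z$, while $[12]$ and $[31]$ are non-zero constants.
By \eqref{cubic}, $g_+=0$ or $a_1\ge0$. The argument on $Z^-$ is the same.

(c) The linear term of \eqref{JK} is $J(0)K(p)=2(k\cdot p)C(0)$.
For a null vector $v$, the tensor $v^{\otimes s}$ is a fixed multiple of $K(v)v^{\otimes\ell}$.
So $J(0)v^{\otimes s}$ is a fixed non-zero multiple of $(k\cdot v)^s(e_3,B_0e_2)$.
On the curve \eqref{curve} we have $\varepsilon_s=z^{-s}v^{\otimes s}$ with $v$ fixed and $k\cdot v\ne0$,
and $a_1=-s$. Comparing coefficients of $z^{-s}$ gives the result.
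\end{proof}

We now use \eqref{noether} with $n=3$. For a Killing tensor the term containing $S_4$ drops out.
So the variation of $S_3$ under $R_\xi$ is a divergence on free solutions.
The same is true for the Lie derivative along a Killing vector.

\begin{lemma}\label{ward}
Let $Y$ be a linear differential operator with polynomial coefficients, under which the variation of $S_3$
is a divergence on free solutions. Suppose that $Y$ acts on the plane waves with states $e_1,e_2,e_3$
by a matrix $\sigma(p)$, modulo gauge. Then on $Z_3^\circ$
\begin{equation}
A(\sigma(p_1)e_1,e_2,e_3)+A(e_1,\sigma(p_2)e_2,e_3)+A(e_1,e_2,\sigma(p_3)e_3)=0 .
\label{wardeq}
\end{equation}
\end{lemma}

\begin{proof}
Let the spinors of the three plane waves vary freely near a point of $Z_3^\circ$ at which
$q=p_1+p_2+p_3$ is a submersion, and take the components of $q$ as four of the coordinates.
By \eqref{first}, the pure gauge terms contribute only divergences to the variation of the cubic density.
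Hence $\sum_iV(\dots,\sigma e_i,\dots)e^{iq\cdot x}$ is the divergence of a finite sum
$\sum_\beta x^\beta w_\beta e^{iq\cdot x}$, with $w_\beta$ holomorphic in the spinors.
The linear functional
\[
\sum_\beta x^\beta w_\beta e^{iq\cdot x}\ \longmapsto\
\sum_\beta(i\partial_q)^\beta w_\beta\big|_{q=0}
\]
annihilates $x$-derivatives. Applying it gives \eqref{wardeq} on a dense subset of $Z_3^\circ$.
\end{proof}

For constant parameters only $R^{(s)}$ acts non-trivially, by Lemma~\ref{symbols}.
Write $B_0(u)=T_u$ for $u\in U_1$ and $B_0(u)=iQ_u$ for $u\in U_2$,
and extend both complex linearly in $u$. For real $u$, $T_u$ is anti-Hermitian and $Q_u$ is Hermitian.
Since $R$ is real, their matrices on $\cH^h$ and $\cH^{-h}$ are complex conjugate.
So both are real on $\cH^0$, and for the bilinear pairing $T_u$ is skew and $Q_u$ is symmetric.

\begin{proposition}\label{sectors}
\begin{enumerate}
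\item[(a)] $T_u$ vanishes on helicities $|h|\ge2$ and is real on $\cH^{\pm1}$.
$Q_u$ vanishes on helicities $|h|\ge3$ and is real on $\cH^{\pm2}$.
\item[(b)] There is an orthogonal decomposition $\cH=\cH_0\oplus\cdots\oplus\cH_r$, compatible with helicity,
such that $Q_u=\kappa_\alpha(u)$ on $\cH_\alpha$, where the $\kappa_\alpha$ are distinct linear forms on $U_2$ and $\kappa_0=0$.
For $\alpha\ge1$, $\cH_\alpha$ contains exactly one spin $2$ field, and $\kappa_\alpha$ vanishes on the spin $2$ fields
of the other sectors. The amplitude $A$ vanishes on states from sectors that are not all equal.
\item[(c)] The bracket $[u,v]=T_uv$ makes $U_1$ a compact Lie algebra, and $T$ is a representation of it.
Let $\fz$ be the kernel of $T$. Then $\fz^\perp$ is a sum of ideals $\fg_\alpha\subset\cH^1_\alpha$,
and $\fg_\alpha$ acts only on $\cH_\alpha$. The space $\fz\otimes\C$ is the sum of its intersections with the $\cH^1_\alpha$.
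\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $s\in\{1,2\}$ and $h>s$. The amplitude on $Z^+$ with helicities $(s,h,-h)$ has $d=s<h$.
By Lemma~\ref{symbols}, Killing tensors of spin $h$ act trivially through $R^{(d)}$.
The exponent belonging to the leg of helicity $h$ is $s-2h<0$. So $g_+=0$ by Lemma~\ref{soft}(b),
and $B_0$ vanishes on $\cH^h$ by Lemma~\ref{soft}(c).

For real $u,v,w\in U_s$ let $\tau(u,v,w)$ be $(w,T_uv)$ or $(w,Q_uv)$, with $v$ of helicity $s$.
By Lemma~\ref{soft}(c) this is a fixed multiple of the coefficient of
$[12]^{3s}([23][31])^{-s}$. Symmetry of the vertex in its first two legs, and Hermiticity, give
\[
\tau(u,v,w)=(-1)^s\tau(v,u,w)=(-1)^s\,\overline{\tau(u,w,v)} .
\]
Applying these two relations alternately, three times each, gives $\tau=\bar\tau$.
So $\tau$ is real, totally skew for $s=1$, and totally symmetric for $s=2$.

(b) Apply \eqref{wardeq} with $\sigma=i(\xi\cdot p)Q_u$. At a generic point, $\sum p_i=0$ is the only linear relation
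among the momenta. Hence
\begin{equation}
A(Q_ue_1,e_2,e_3)=A(e_1,Q_ue_2,e_3)=A(e_1,e_2,Q_ue_3).
\label{QA}
\end{equation}
For helicities $(2,h,-h)$, Lemma~\ref{soft}(c) turns this into $Q_{Q_uv}=Q_vQ_u=Q_uQ_v$.
So the $Q_u$ commute. Let the $\cH_\alpha$ be their joint eigenspaces. By (a) their spin $2$ parts are real.
If $v$ is a spin $2$ field in $\cH_\beta$, the last identity gives
$\kappa_\alpha(v)(\kappa_\alpha-\kappa_\beta)=0$, so $\kappa_\alpha(v)=0$ for $\alpha\ne\beta$.
A non-zero $\kappa_\alpha$ is therefore non-zero on some spin $2$ field of $\cH_\alpha$.
For two such fields, $Q_uv=Q_vu$ reads $\kappa_\alpha(u)v=\kappa_\alpha(v)u$, so they are proportional.
The last assertion of (b) follows from \eqref{QA}.

(c) Apply \eqref{wardeq} with $\sigma=T_u$ and helicities $(1,h,-h)$. This gives $[T_u,T_v]=T_{T_uv}$,
which together with (a) proves the first assertion. Let $\Pi_\alpha$ be the projection onto $\cH_\alpha$.
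By (b) and Lemma~\ref{soft}(c), $T_{\Pi_\alpha v}=\Pi_\alpha T_v\Pi_\alpha$ for $v\in\cH^1$.
The kernel of $v\mapsto T_v$ on $\cH^1$ is $\fz\otimes\C$, because $T_v$ is anti-Hermitian for real $v$.
So $\Pi_\alpha$ preserves $\fz\otimes\C$ and its orthogonal complement.
If $v\in\fz^\perp$ is real, then $T_{\Pi_\alpha v}$ is anti-Hermitian, so the imaginary part of
$\Pi_\alpha v$ lies in $\fz\cap\fz^\perp=0$. Thus $\fg_\alpha=\Pi_\alpha\fz^\perp$ is a real subspace of $\fz^\perp$
that acts only on $\cH_\alpha$. It is an ideal, since all brackets lie in $\fz^\perp$ by the skew-symmetry of $\tau$.
\end{proof}

\begin{proposition}\label{nohigher}
All remaining charges vanish: $B_t(u)=0$ for $u\in U_s$ whenever $\ell+t\ge2$.
\end{proposition}

\begin{proof}
Fix $u$, suppose the statement fails, and take the least $t$ with $\ell+t\ge2$ and $B=B_t(u)\ne0$.
We first show that the matrices \eqref{sigma} for this $t$ satisfy \eqref{wardeq} for all states.

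If $s\ge3$ and $\xi$ is homogeneous of degree $t$, then only the part $R^{(s+t)}_\xi$ acts non-trivially,
by Lemma~\ref{symbols} and the minimality of $t$. So Lemma~\ref{ward} applies with $Y=R_\xi$.

If $s=2$, then $t=1$ and $\xi$ is a Lorentz generator. Let $\mathcal L_\xi$ be the Lie derivative.
On states in $\cH_\alpha$, the operator $R^{(2)}_\xi-\kappa_\alpha(u)\mathcal L_\xi$ acts trivially for constant $\xi$.
For a Lorentz generator it therefore acts by a matrix, as in the proof of Lemma~\ref{symbols}.
That matrix has degree $0$ in $p$, whereas covariance requires degree $1$. So it vanishes.
Lemma~\ref{ward} with $Y=R_\xi-\kappa_\alpha(u)\mathcal L_\xi$ now gives \eqref{wardeq} for three states in $\cH_\alpha$.
By Lemma~\ref{soft}(a) and Proposition~\ref{sectors}(b), $\sigma_\xi$ preserves each sector.
So for states from unequal sectors every term of \eqref{wardeq} vanishes.

Equation \eqref{wardeq} is linear in $\xi$, so we may take $\xi$ complex.
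It then holds for $\sigma=PB$, where $P$ is any polynomial of bidegree $(\ell-t,\ell+t)$ in $(\lambda,\tl)$.
At a generic point of $Z^+$ the $\tl_i$ are pairwise independent.
Since $\ell+t\ge2$, we can choose $P$ to vanish on legs $1$ and $3$ but not on leg $2$. Hence
\begin{equation}
A(e_1,Be_2,e_3)=0\quad\text{on }Z^+\text{, for all states.}
\label{kill}
\end{equation}

If $t=0$, the same argument applies on $Z^-$. Lemma~\ref{soft}(a), with $Be_2$ in place of $e_2$, gives $B^2=0$.
As $B$ is anti-Hermitian, $B=0$.

Let $t\ge1$. The entry $(e_3,Be_2)$ can be non-zero only if $h_2+h_3=t$.
For these helicities, the only amplitude of $V^{(s+t)}$ with $h_1=\pm s$ allowed by the degree condition
after \eqref{cubic} is the one on $Z^+$ with $h_1=s$. So \eqref{kill} and Lemma~\ref{soft}(a) again give $B^2=0$.
Next, the matrices $\sigma$ that satisfy \eqref{wardeq} for all states are closed under commutators.
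Commuting $\xi'B$ with $\xi''B^\dagger$, we see that they include $P[B,B^\dagger]$ for every $P$ of bidegree
$(2\ell,2\ell)$. Since $2\ell\ge2$, equation \eqref{kill} holds with $[B,B^\dagger]$ in place of $B$, and
Lemma~\ref{soft}(a) gives $B[B,B^\dagger]=0$. Together with $B^2=0$ this yields $BB^\dagger B=0$.
Then $(B^\dagger B)^2=0$, and so $B=0$.
\end{proof}

Theorem~\ref{sources} follows from Lemma~\ref{symbols} and Propositions~\ref{sectors} and~\ref{nohigher}.
The statement about Lorentz generators uses the comparison of $R^{(2)}_\xi$ with $\mathcal L_\xi$ in the last proof.

\section{Classification of interactions}
\label{allorders}

We begin with the existence of the models.

\begin{proof}[Proof of Proposition~\ref{exist}]
A standard theory is invariant under the diffeomorphisms of each sector $\alpha\ge1$,
the Yang--Mills transformations, and the linear gauge transformations of the fields of spin $s\ge2$ in sector $0$.
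So it is an interaction.

For a duality rotation, write the Maxwell term as $-\frac12F^I\wedge{*F^I}$.
At linear order the equation for $F$ obtained from \eqref{dual} is $(*-a)F=b\,dA$.
It can be solved algebraically, and hence iteratively to all orders.
On self-dual parts the linear solution is
\begin{equation}
F^+=(i-a)^{-1}b\,(dA)^+=\Lambda\,(dA)^+ .
\label{rotate}
\end{equation}
Up to a divergence, the resulting quadratic action is the Maxwell action for $A$ with kinetic matrix
$b^T(1+a^2)^{-1}b=\Lambda^\dagger\Lambda=1$.

Under a diffeomorphism of one sector, let the $F^I$ of that sector vary by
$d\,\iota_\xi F^I+\iota_\xi dF^I$, and leave the others fixed. The term $S$ in \eqref{dual} is invariant.
After an integration by parts, the variation of the added terms has the form
$\int Y_I\wedge dF^I$, with local one-forms $Y_I$ that are linear in $\xi$ and in the fields.
Since $b$ is invertible, this is cancelled by a local variation of $A$.
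The other gauge symmetries and $\delta A=d\epsilon$ evidently preserve $S^\sharp$.
Eliminating the auxiliary fields $F^I$ preserves all these invariances.
\end{proof}

By \eqref{rotate}, the cubic amplitude of the rotated theory is that of the standard theory,
with $\Lambda$ or $\bar\Lambda$ applied to the neutral photon states according to their helicity.
Likewise, adding a term of degree $N$ to some $W_\alpha$ changes the rotated action at degree $N$
by the linearization of that term, with \eqref{rotate} substituted.

The next lemma is a standard consequence of the completeness of the Bianchi identities \cite{BBH}.

\begin{lemma}\label{generators}
Let $\Delta(\xi,\phi)$ be local, covariant, linear in $\xi$ and of degree $j\ge1$ in $\phi$,
with $\Delta\cdot S_2=0$. Then the gauge transformations of any interaction can be changed so that $R_j$ becomes
$R_j-\Delta$, while $S$ and $R_1,\dots,R_{j-1}$ stay the same.
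\end{lemma}

\begin{proof}
Remove the derivatives from $\xi$ in $\int\langle\Delta,E\phi\rangle=0$.
This gives a relation, with polynomial coefficients, among the derivatives of $E\phi$.
These derivatives are linear functions of the jet variables. By \eqref{resolution}, the linear relations among them
are generated by the Bianchi identity $K^\dagger E\phi=0$.
Any polynomial relation among linear functions is a combination of linear relations and antisymmetric (Koszul) ones.
Undoing the integration by parts gives $\Delta=K\zeta+YE\phi$, where $\zeta=\zeta(\xi,\phi)$ is local and
$Y=Y(\xi,\phi)$ is a skew-adjoint differential operator.
Now replace $\delta_\xi\phi$ by $\delta_\xi\phi-\delta_\zeta\phi-Y\,\delta S/\delta\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $S$ be an interaction. We first construct a model $S'$ with the same operators $T$ and $Q$.
By Proposition~\ref{sectors}, the decomposition into sectors is real on all species except possibly $\fz$.
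If it is real on $\fz$ too, no rotation is needed. Otherwise choose a unitary map $\Lambda$ of $\fz\otimes\C$
that sends each intersection with $\cH^1_\alpha$ to the complexification of a real subspace.
After multiplication by a generic phase, $\operatorname{Im}\Lambda$ is invertible.

Take the standard theory with these sectors, the Lie algebras and representations of Proposition~\ref{sectors}(c),
and $W_\alpha=0$. In it a constant vector parameter of sector $\alpha$ acts on that sector by a fixed
multiple of $\gamma_\alpha\,\xi\cdot\partial$, so $\gamma_\alpha$ can be chosen to reproduce $\kappa_\alpha$.
Let $S'$ be this theory, rotated if necessary so that the photon states in $\fz\otimes\C$ are transformed by $\Lambda$.
By Lemma~\ref{soft}(c), $S'$ has the same $T$ and $Q$ as $S$.

Suppose inductively that $S$ and $S'$ agree in degrees less than $N$, where $N\ge3$. Put $V=S_N-S'_N$,
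and let primes denote the gauge transformations of $S'$.

\emph{Step 1. The vertex $V$ is gauge invariant.}
Subtract the identities \eqref{noether} of the two theories for $n=2,\dots,N-2$ in turn.
Each gives $(R_{n-1}-R'_{n-1})\cdot S_2=0$, so by Lemma~\ref{generators} we may assume that
$R_j=R'_j$ for $j\le N-3$. The case $n=N-1$ then reads
\begin{equation}
R_0\cdot V+(R_{N-2}-R'_{N-2})\cdot S_2=0 ,
\label{diff}
\end{equation}
which proves the claim.

\emph{Step 2. After a redefinition, $V$ is a curvature vertex.}
For $N\ge4$ this is Theorem~\ref{curvature}(a). For $N=3$, the pair $V$, $R_1-R_1'$ satisfies \eqref{first}.
All its operators $B_t$ vanish: $T$ and $Q$ are the same in the two theories, and the others are zero in both
by Proposition~\ref{nohigher}. By Lemma~\ref{symbols} all Killing tensors act trivially.
Lemma~\ref{soft}(b), applied to each leg, gives the hypothesis of Theorem~\ref{curvature}(b).
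The redefinition that removes the trivial part of $V$ changes neither the lower terms of $S$ nor the cubic amplitude.

\emph{Step 3. The amplitude of $V$ is invariant under $T$ and does not mix sectors.}
Now $R_0\cdot V=0$. By \eqref{diff} and Lemma~\ref{generators} we may assume that $R_j=R'_j$ for $j\le N-2$.
For constant $\xi$, the difference of the identities \eqref{noether} with $n=N$ is
\[
R_1\cdot V+(R_{N-1}-R'_{N-1})\cdot S_2=0 .
\]
Evaluate this on $N$ plane wave solutions with total momentum zero.
For spin $1$ parameters it says that the amplitude $A_V$ of $V$ is invariant under $T$.
For spin $2$ parameters and states in sectors $\alpha_1,\dots,\alpha_N$ it gives
\[
\Big(\sum_i\kappa_{\alpha_i}(u)\,p_i\Big)A_V=0\qquad\text{for all }u\in U_2 .
\]
If the $\alpha_i$ are not all equal, then for some $u$ the first factor is non-zero at a generic point
of each component of $Z_N^\circ$. So $A_V=0$ on such states.

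\emph{Step 4. The vertex $V$ can be absorbed in the model.}
In the curvature polynomial that defines $V$, discard the terms that mix sectors.
Average the rest over the compact group that is the closure of the group generated by $T$.
By Step~3 this does not change the amplitude. By Proposition~\ref{injective} it changes $V$ by a trivial vertex,
which we remove by another redefinition. Now $V$ is a sum over sectors of Lorentz and gauge invariant polynomials
in linear curvatures and their derivatives. In each of them replace the flat metric by $g_\alpha$,
derivatives by covariant derivatives, and the linear curvatures of the Yang--Mills field and of $h_\alpha$
by the full ones. Add the result to $W_\alpha$. The new model has the same $T$ and $Q$, and agrees with $S$ through degree $N$.

At stage $N$ the redefinition differs from the identity only in degrees at least $N-1$,
and the $W_\alpha$ change only in degree $N$. So both converge as formal series.
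\end{proof}

Stages $3,\dots,N$ of this proof use \eqref{noether} only for $n\le N$.
Under the hypothesis of Corollary~\ref{unobstructed} they give a redefinition after which $S$ agrees with a model
through degree $N$. Applying the inverse redefinition to the model proves the corollary.

Finally, we show that the duality rotation is needed. Take the Einstein--Maxwell theory of one photon,
together with a second free photon in sector $0$. A suitable rotation gives an interaction
in which $Q$ acts on the helicity $1$ states as a non-zero multiple of
\[
\frac12\begin{pmatrix}1&i\\-i&1\end{pmatrix}.
\]
Here the graviton couples to the stress-energy tensor of a combination $dA^1\pm{*dA^2}$.
By Lemma~\ref{soft}(c), an equivalence changes $Q$ only by real orthogonal transformations,
while $Q$ is real in every standard theory. So this interaction is not equivalent to a standard one.

\section{Concluding remarks}
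\label{remarks}

We have determined all local Poincar\'e invariant interactions of Fronsdal fields with positive kinetic terms
in four dimensional flat spacetime. Of the infinitely many quadratic currents of the free fields,
only the internal charges and the energy-momentum tensor are sources of gauge fields.
In particular, the Bel--Robinson tensor of linearized gravity, and the gravitational zilch and chiral tensors
of Ref.~\cite{AP}, cannot be coupled consistently to higher spin potentials.
A field of spin $s\ge3$ can interact only through its curvature, and only with fields that do not gravitate.
Two self-interacting gravitons always lie in different sectors, whatever the number of derivatives.
Neither an infinite tower of spins nor an infinite expansion in derivatives changes these conclusions.

Positivity and reality enter through the relation between the two terms in \eqref{sigma}
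and the Hermiticity of $Q$ and $iT$. They cannot simply be dropped: with indefinite kinetic terms,
the algebra of gravitons need not be semisimple \cite{BDGH}.
The chiral higher spin theories \cite{PS} are not real and lie outside our setting,
as do actions with inverse powers of derivatives and theories with a cosmological constant.
Our statements concern formal power series, and we have not considered convergence.

We have also not treated the half-integer spins included in Ref.~\cite{AP}.
We expect the methods of Secs.~\ref{vertices} and~\ref{charges} to extend to them.
For spin $3/2$, however, Step~4 would require the nonlinear completion of every linearized supersymmetric invariant,
which does not follow from covariantization alone. A classification that includes gravitinos remains open.

\end{document}
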